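\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sep}{\operatorname{sep}}

\begin{document}
\title[Quasi-isometries without accessibility]{Quasi-isometries between infinitely-ended groups without accessibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G,H$ be finitely generated groups with infinitely many ends, not
necessarily accessible. We put metrics on their spaces of ends and show that a
homeomorphism between these spaces is induced by a quasi-isometry if and only if
it is quasi-M\"obius. We also show that $G,H$ are quasi-isometric if and only if
they have the same quasi-isometry types of limit factors. These are descending
sequences of vertex groups, and in the accessible case we recover the theorem of
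Papasoglu and Whyte. One-ended groups alone do not suffice: we construct a family
of groups, all with the same one-ended subgroups, on which quasi-isometry is a
complete $K_\sigma$ equivalence relation. This proves a conjecture of Thomas.
\end{abstract}

\maketitle

\section*{Introduction}

By Stallings' theorem \cite{St}, a finitely generated group with more than one
end splits over a finite subgroup. The group is {\bf accessible} if finitely many
such splittings decompose it into finite and one-ended groups. Papasoglu and
Whyte \cite{PW} proved that two accessible groups with infinitely many ends are
quasi-isometric exactly when their one-ended vertex groups represent the same set
of quasi-isometry types. Their classification has been extended to
quasi-transitive graphs \cite{H} and to totally disconnected groups \cite{Gi},
again assuming accessibility. Inaccessible groups exist \cite{D}, and Papasoglu
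and Whyte asked how these should be classified. They suggested combining the
one-ended factors with a quasi-conformal structure on the set of ends.

Our first theorem provides such a structure, and shows that it is a complete
invariant by itself. The cross-ratio of four distinct points in a space with
metric $\rho$ is $[a,b,c,d]=\rho(a,c)\rho(b,d)/(\rho(a,b)\rho(c,d))$. A
homeomorphism $\phi$ is {\bf quasi-M\"obius} \cite{V} if
$[\phi a,\phi b,\phi c,\phi d]\le\eta([a,b,c,d])$ for some homeomorphism $\eta$
of $[0,\infty)$. Its inverse is then quasi-M\"obius as well.

\begin{theorem}\label{Ends}
The space of ends $\Omega G$ of a finitely generated group $G$ with infinitely
many ends carries a metric, canonical up to quasi-M\"obius equivalence, with the
following property. For any two such groups $G,H$, a homeomorphism
$\Omega G\to\Omega H$ is quasi-M\"obius if and only if it is induced by a
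quasi-isometry $G\to H$. This quasi-isometry is unique up to bounded distance.
\end{theorem}

The model is Paulin's theorem on boundaries of hyperbolic groups \cite{Pa}. It
has versions for the Morse boundary \cite{CCM}, which is in general neither
compact nor metrizable, and for relatively hyperbolic groups \cite{MS}, \cite{PS},
where the maps must also respect the peripheral structure. Some such extra
condition is needed for the Bowditch boundary \cite[Remark 1.6]{HL}, and
Dunwoody's inaccessible group has no terminal peripheral structure \cite{BDM}.
Theorem \ref{Ends} requires nothing beyond the metric.

The statement of Papasoglu and Whyte also extends in its original form, once
one-ended vertex groups are suitably generalized. By a {\bf splitting} of $G$ we
mean an action on a tree, without inversions, with finite edge stabilizers and
finitely many orbits of edges. A {\bf factor} is a vertex stabilizer of a
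splitting. A {\bf limit factor} is a sequence $A_1\ge A_2\ge\cdots$ of infinite
factors such that, in every splitting of $G$, some $A_n$ fixes a vertex. Two limit
factors $(A_n)$ and $(B_m)$ are {\bf quasi-isometric} if there are indices
$n_1<n_2<\cdots$ and $m_1<m_2<\cdots$, and coarsely Lipschitz maps
\[
A_{n_1}\leftarrow B_{m_1}\leftarrow A_{n_2}\leftarrow B_{m_2}\leftarrow\cdots,
\]
such that the composite of any two consecutive maps is at bounded distance from
the inclusion.

\begin{theorem}\label{Limit}
Two finitely generated groups with infinitely many ends are quasi-isometric if
and only if each limit factor of either group is quasi-isometric to a limit
factor of the other.
\end{theorem}

In an accessible group the limit factors are the sequences which stabilize at a
one-ended vertex group, so this contains the classification in \cite{PW}. In an
inaccessible group the terms of a limit factor can be as complicated as the group
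itself. One might hope that the one-ended factors, or at least the one-ended
subgroups, still carry most of the information. They do not. Put
$\PP=\prod_{i\ge1}\{0,\dots,i\}$. One-ended groups are always understood to be
finitely generated.

\begin{theorem}\label{Examples}
There are a one-ended group $Q$ and a Borel family $(J_p)_{p\in\PP}$ of marked
$5$-generator groups with infinitely many ends such that:
\begin{enumerate}
\item $J_p$ contains $Q$, every one-ended subgroup of $J_p$ is conjugate into $Q$,
and $J_p$ has no one-ended factor;
\item $J_p$ and $J_{p'}$ are quasi-isometric if and only if
$\sup_i|p_i-p'_i|<\infty$.
\end{enumerate}
\end{theorem}

Rosendal \cite{R} proved that the bounded difference relation on $\PP$ is a
{\bf complete $K_\sigma$} equivalence relation: it is $\sigma$-compact, and every
$\sigma$-compact equivalence relation on a Polish space is Borel reducible to it.
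Thomas \cite{T} showed that quasi-isometry of finitely generated groups is
$K_\sigma$ and not smooth, and conjectured that it is complete. Theorem
\ref{Examples} therefore gives:

\begin{theorem}\label{Complete}
Quasi-isometry of finitely generated groups is a complete $K_\sigma$ equivalence
relation. It remains complete on the groups satisfying Theorem
\ref{Examples}{\rm (1)}.
\end{theorem}

In this sense, fixing all the one-ended data leaves a problem as hard as the
classification of all finitely generated groups.

\section{Constructing the Metric}

All graphs are connected and of bounded valence. We identify a graph $X$ with its
vertex set, write $B(x,r)$ for closed balls of integer radius, and write
$\Omega X$ for the space of ends. A subset is connected if it spans a connected
subgraph. The {\bf boundary} of $U\subset X$ is the set of edges with exactly one
endpoint in $U$. If it is finite, each end lies either in $U$ or in its
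complement, according to where its rays eventually go. A finite set $W$
{\bf separates} two ends if they lie in different components of $X\setminus W$.
In that case any connected set containing both ends meets $W$. Note also that if
$W$ is connected, so is the complement of any component of $X\setminus W$.

We measure cross-ratios by counting nested annuli, an idea due to Bowditch
\cite{B}. The new ingredient is the choice of annuli.

An {\bf annulus} is a pair $\alpha=(\alpha^-,\alpha^+)$ of nonempty connected sets
with finite boundary for which there is a ball of some radius $s\ge1$, called a
{\bf neck}, such that
\begin{itemize}
\item every path from $\alpha^-$ to $\alpha^+$ meets the neck, and
\item $\dist(\alpha^-,\alpha^+)\ge 3s^2$.
\end{itemize}
The exponent $2$ plays its role in Lemma \ref{wide}.

Write $\alpha<\beta$ if $\alpha^+\cup\beta^-=X$. This implies
$\alpha^-\subset\beta^-$ and $\beta^+\subset\alpha^+$, so the relation is
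transitive. For nonempty finite sets $S,S'$ of vertices and ends, let $(S|S')$ be
the supremum of the lengths $m\ge0$ of chains $\alpha_1<\dots<\alpha_m$ with
$S\subset\alpha_1^-$ and $S'\subset\alpha_m^+$. It is symmetric in $S$ and $S'$.
We write $(ab|cd)$ for $(\{a,b\}|\{c,d\})$, and so on.

\begin{lemma}\label{cross}
\begin{enumerate}
\item For any annuli $\alpha,\beta$, one of the four sets
$\alpha^\pm\cap\beta^\pm$ is empty. In particular $(ab|cd)$ and $(ac|bd)$ are not
both positive.
\item If $\alpha_1<\dots<\alpha_m$, and $s$ is the least radius of their necks,
then $\dist(\alpha_1^-,\alpha_m^+)\ge 2ms^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let the necks have radii $s,s'$, say with $s\le s'$. If the four sets are
nonempty, both $\beta^-$ and $\beta^+$ contain a path from $\alpha^-$ to
$\alpha^+$. Both then meet the neck of $\alpha$, so
$\dist(\beta^-,\beta^+)\le2s<3s'^2$, a contradiction.

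(2) Follow a path from $\alpha_1^-$ to $\alpha_m^+$, and let $t_i$ be the first
time it is in $\alpha_i^+$. Then $t_1\ge3s^2$. At time $t_i-1$ it is in
$\alpha_{i+1}^-$, so $t_{i+1}-t_i\ge3s^2-1\ge2s^2$.
\end{proof}

\begin{lemma}\label{balls}
\begin{enumerate}
\item If $B(p,r)$ separates the ends $a,b$, then $(p|ab)\le r$. If moreover
$B(p',r)$ separates $c,d$, then $(ab|cd)\le\dist(p,p')+2r$.
\item For $r,k\ge1$ there is $t=t(r,k)\ge r$ with the following property. For
each vertex $p$ and each component $U$ of $X\setminus B(p,t)$, there is a chain
$\alpha_1<\dots<\alpha_k$ such that $\alpha_k^+=U$ and $\alpha_1^-$ is the
complement of a component of $X\setminus B(p,r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A side of an annulus which contains $a$ and $b$ meets $B(p,r)$, and similarly for
$c,d$. So (1) follows from Lemma \ref{cross}(2). For (2), put $t_0=r$,
$t_i=t_{i-1}+3t_{i-1}^2$ and $t=t_k$. Let $U_i$ be the component of
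$X\setminus B(p,t_i)$ containing $U$. Then
$\alpha_i=(X\setminus U_{i-1},U_i)$ is an annulus with neck $B(p,t_{i-1})$, and
these annuli form the required chain.
\end{proof}

Because annuli do not cross, the numbers $(S|S')$ behave like distances in a tree.

\begin{lemma}\label{tree}
Let $o$ be a vertex.
\begin{enumerate}
\item For any ends $a,b,c$ we have $(o|ac)\ge\min\{(o|ab),(o|bc)\}-1$.
\item For distinct ends $a,b,c,d$, the numbers
\[
(o|ab)+(o|cd)-(o|ac)-(o|bd)\quad\text{and}\quad(ab|cd)-(ac|bd)
\]
differ by at most $28$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take chains $(\alpha_i)$ from $o$ to $\{a,b\}$ and $(\beta_i)$ from $o$ to
$\{b,c\}$, of the same length $m\ge2$. If $c\in\alpha_{m-1}^+$ or
$a\in\beta_{m-1}^+$, then $(o|ac)\ge m-1$. Otherwise $c\in\alpha_m^-$ and
$a\in\beta_m^-$. Then each of the four sets $\alpha_m^\pm\cap\beta_m^\pm$ contains
one of $o,a,b,c$, contradicting Lemma \ref{cross}.

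(2) We first show that for any vertex or end $x$,
\begin{equation}\label{add}
(Sx|S')+(S|S'x)-2\le(S|S')\le(Sx|S')+(S|S'x)+1 .
\end{equation}
Given a chain from $S$ to $S'$, let $i$ be the last index with $x\in\alpha_i^+$,
or $0$ if there is none. Then $x\in\alpha_j^-$ for $j\ge i+2$, which gives the
upper bound. For the lower bound take chains $\alpha_1<\dots<\alpha_m$ from $S$ to
$S'x$ and $\beta_1<\dots<\beta_n$ from $Sx$ to $S'$. As $(S|S')\ge\max\{m,n\}$, we
may assume $m,n\ge2$. Three of the sets $\alpha_m^\pm\cap\beta_1^\pm$ contain $S$,
$x$ and $S'$ respectively, so the fourth, $\alpha_m^-\cap\beta_1^+$, is empty. This
gives $\alpha_{m-1}<\beta_2$, and hence a chain of length $m+n-2$ from $S$ to $S'$.

By (\ref{add}), the following hold with error at most $6$. All terms are finite by
Lemma \ref{balls}(1).
\begin{align*}
(o|ab)&\approx(ocd|ab)+(oc|abd)+(od|abc)+(o|abcd),\\
(o|cd)&\approx(oab|cd)+(oa|bcd)+(ob|acd)+(o|abcd),\\
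(o|ac)&\approx(obd|ac)+(ob|acd)+(od|abc)+(o|abcd),\\
(o|bd)&\approx(oac|bd)+(oa|bcd)+(oc|abd)+(o|abcd).
\end{align*}
Subtracting the last two lines from the first two leaves
$(ocd|ab)+(oab|cd)-(obd|ac)-(oac|bd)$. By (\ref{add}) again, this is within $4$ of
$(ab|cd)-(ac|bd)$.
\end{proof}

Put $q(a,b)=2^{-(o|ab)}$ for ends $a,b$. By Lemma \ref{balls}, $q(a,b)=0$ exactly
when $a=b$, and $q(a,b)$ is small exactly when a large ball about $o$ fails to
separate $a$ from $b$. By Lemma \ref{tree}(1),
$q(a,c)\le2\max\{q(a,b),q(b,c)\}$. For such a function, Frink's chain construction
\cite{F} gives a metric $\rho$ with $q/4\le\rho\le q$. This is our metric on
$\Omega X$, and it induces the usual topology. By Lemma \ref{tree}(2) there is a
universal constant $C_0$ with
\begin{equation}\label{ratio}
C_0^{-1}\,2^{(ab|cd)-(ac|bd)}\le[a,b,c,d]\le C_0\,2^{(ab|cd)-(ac|bd)} .
\end{equation}
In particular, the automorphisms of $X$ are uniformly quasi-M\"obius.

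\section{Recovering Quasi-Isometries}

In this section we prove Theorem \ref{Ends}. A {\bf triple} is a set of three
ends, and a vertex $p$ is an {\bf $r$-centre} of a triple if $B(p,r)$ separates its
ends pairwise. Call $X$ {\bf bushy} if, for some $r_0\ge1$, every vertex is an
$r_0$-centre of some triple. Cayley graphs with infinitely many ends are bushy, as
are quasi-transitive graphs with infinitely many ends. We prove the theorem for all
bushy graphs.

One direction is straightforward. It also shows that the quasi-M\"obius class of
$\rho$ is independent of the base point and, for a group, of the generating set.

\begin{lemma}\label{forward}
The homeomorphism $\phi:\Omega X\to\Omega X'$ induced by a quasi-isometry
$f:X\to X'$ is quasi-M\"obius.
\end{lemma}

\begin{proof}
Let $L$ be an integer bounding the constants of $f$. For $U\subset X$, let $U'$ be
the $2L$-neighbourhood of $f(U)$. If $U$ is connected with finite boundary then so
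is $U'$, and $U'$ contains the images of the ends in $U$. If $U\cup V=X$ then
$U'\cup V'=X'$. Any path from $U'$ to $V'$ is followed, at bounded distance, by the
image of a path from $U$ to $V$. Hence if $B(p,s)$, with $s\ge1$, meets all paths
from $U$ to $V$, then $B(f(p),Cs)$ meets all paths from $U'$ to $V'$, where $C$ is
an integer depending only on $L$.

Apply this to $U=\alpha_1^-$ and $V=\alpha_m^+$ for a chain of length $m$, using its
smallest neck. By Lemma \ref{cross}(2),
\[
\dist(U',V')\ge 2ms^2/L-5L\ge3(Cs)^2
\]
for a suitable $m$ depending only on $L$. So $(U',V')$ is an annulus. Cutting a long
chain into blocks of length $m$, we obtain
$(\phi a\,\phi b|\phi c\,\phi d)\ge\lfloor(ab|cd)/m\rfloor$. We may assume the same
holds for $\phi^{-1}$.

Let $u=(ab|cd)-(ac|bd)$, and let $u'$ be the corresponding number for the images.
By Lemma \ref{cross}(1), $u'\le mu+m$ if $u\ge0$, and $u'\le u/m+m+1$ if $u<0$. The
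lemma now follows from (\ref{ratio}).
\end{proof}

For the converse we follow Paulin in representing vertices by triples. For triples
$\tau,\tau'$, let $(\tau\|\tau')$ be the maximum of $(ab|cd)$ over distinct
$a,b\in\tau$ and distinct $c,d\in\tau'$. Note that $(\tau\|\tau)=0$.

\begin{lemma}\label{centres}
Let $p,p'$ be $r$-centres of $\tau,\tau'$. Then
$(\tau\|\tau')\le\dist(p,p')+2r$. If $\dist(p,p')>t(r,k)+r$, then
$(\tau\|\tau')\ge k$.
\end{lemma}

\begin{proof}
The first claim is Lemma \ref{balls}(1). For the second, let $U$ be the component of
$X\setminus B(p,t(r,k))$ containing $B(p',r)$. Its complement is connected and misses
$B(p',r)$, so $U$ contains at least two ends of $\tau'$. In the chain given by Lemma
\ref{balls}(2), $\alpha_1^-$ contains at least two ends of $\tau$.
\end{proof}

The difficulty, which does not arise for hyperbolic groups, is that a triple need
not have an $r$-centre for any $r$ fixed in advance. We must use cross-ratios to
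recognize the triples which do. The next lemma says that the others are surrounded by
many well separated ends.

\begin{lemma}\label{wide}
Let $X$ be bushy. For every $N$ there is $R$ such that, if a triple $\tau$ has no
$R$-centre, then there are distinct ends $\xi_1,\dots,\xi_N\notin\tau$ with
$(\xi_i\xi_j|ab)=0$ for all $i\ne j$ and all distinct $a,b\in\tau$.
\end{lemma}

\begin{proof}
Let $B$ be a ball of least radius $r$ separating $\tau$ pairwise, and put
$s=\lceil\sqrt r\,\rceil$. We take $R$ so large that $r>R$ implies
$s\ge\max\{r_0,2\}$ and $r\ge(N+3)(6s+3)$.

Let $W$ be a ball of radius $s$. Since $s<r$, a unique component $C(W)$ of
$X\setminus W$ contains at least two ends of $\tau$. It meets $B$. Call
$D(W)=X\setminus C(W)$ the {\bf shadow} of $W$. It is connected, and every edge
leaving it starts in $W$. If $x\in D(W)$, then $W$ meets every connected set containing
$x$ and $B$. So a vertex lies in only finitely many shadows, and every shadow is
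contained in a maximal one. Call $W$ maximal if its shadow is.

We claim that for maximal balls $W,W'$,
\begin{equation}\label{shadow}
\dist(W,W')\ge2\quad\text{implies}\quad\dist(D(W),D(W'))\ge2 .
\end{equation}
Indeed, $W'$ lies in one component of $X\setminus W$. If this is not $C(W)$, then
$W\cup C(W)$ is connected and misses $W'$, so it lies in $C(W')$. Then $D(W')$ is a
proper subset of $D(W)$, contrary to maximality. So $W'\subset C(W)$, and likewise
$W\subset C(W')$. Now $D(W)$ is connected, misses $W'$ and contains $W$, so it lies in
$C(W')$. The shadows are thus disjoint, and an edge between them would join $W$ to
$W'$. This proves (\ref{shadow}).

Let $K$ be the union of the maximal balls whose shadows meet $B$. These balls meet
$B$, and their shadows cover $B$. By (\ref{shadow}), $K$ is connected. Moreover $K$
separates $\tau$ pairwise. For a component of $X\setminus K$ containing two ends of
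$\tau$ would lie in $C(W)$ for each of these balls $W$, and would therefore miss $B$.

Thus $K$ is not contained in a ball of radius less than $r$. Being connected, it
contains $N+3$ points at mutual distance at least $6s+3$. Among the balls making up
$K$, choose balls $W_i$ containing these points, so that
$\dist(W_i,W_j)\ge2s+3$ for $i\ne j$. Their shadows are disjoint by (\ref{shadow}).
As $s\ge r_0$, each $D(W_i)$ contains an end $\xi_i$. Discard those which belong to
$\tau$.

Suppose that an annulus $\alpha$ has $\xi_i,\xi_j\in\alpha^-$ and $a,b\in\alpha^+$.
Then $\alpha^-$ meets $W_i$ and $\alpha^+$ meets $B$, so
\[
\dist(\alpha^-,\alpha^+)\le2s+2r\le3s^2 .
\]
Hence the neck of $\alpha$ has radius at most $s$, and lies in a ball $W$ of radius
$s$. The component $C(W)$ contains $a$ or $b$, so it meets $\alpha^+$ and is therefore
disjoint from $\alpha^-$. Consequently $\alpha^-\subset D(W')$ for some maximal $W'$.
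This shadow meets both $D(W_i)$ and $D(W_j)$. By (\ref{shadow}),
$\dist(W_i,W_j)\le2s+2$, a contradiction.
\end{proof}

We can now prove Theorem \ref{Ends}.

\begin{proof}
Let $X,X'$ be bushy with constant $r_0$, and let $\phi:\Omega X\to\Omega X'$ be
quasi-M\"obius. By (\ref{ratio}) and Lemma \ref{cross}(1), there is a nondecreasing
integer-valued function $\theta\ge0$ with
\begin{equation}\label{theta}
(\phi a\,\phi b|\phi c\,\phi d)\le\theta\bigl((ab|cd)\bigr)
\end{equation}
whenever $a\ne b$ and $c\ne d$, and likewise for $\phi^{-1}$. For each vertex $x$ of
$X$ or $X'$ choose a triple $\tau_x$ with $r_0$-centre $x$.

Put $t=t(r_0,\theta(0)+1)$, and let $N$ exceed the number of components of the
complement of any ball of radius $t$ in $X$. Let $R\ge r_0$ be given by Lemma
\ref{wide} for $X'$ and $N$. We claim that $\phi\tau_x$ has an $R$-centre for every
$x\in X$. If not, pulling back the ends given by that lemma yields
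$\xi_1,\dots,\xi_N\in\Omega X$ with $(\xi_i\xi_j|ab)\le\theta(0)$ for $i\ne j$ and
distinct $a,b\in\tau_x$. Two of them, $\xi_i$ and $\xi_j$, lie in the same component of
$X\setminus B(x,t)$. Lemma \ref{balls}(2) then gives a chain of length $\theta(0)+1$
from two ends of $\tau_x$ to $\{\xi_i,\xi_j\}$, a contradiction.

Let $f(x)$ be an $R$-centre of $\phi\tau_x$. Define $\bar f:X'\to X$ in the same way
from $\phi^{-1}$, increasing $R$ if necessary. Lemma \ref{centres} and (\ref{theta})
show that if $\tau,\tau'$ have $R$-centres at bounded distance, then any $R$-centres of
$\phi\tau,\phi\tau'$ are at bounded distance. The same holds for $\phi^{-1}$. Applied
to $\tau_x,\tau_y$ for adjacent $x,y$, this shows that $f$ and $\bar f$ are Lipschitz.
Applied to $\phi\tau_x$ and $\tau_{f(x)}$, which share the centre $f(x)$, it shows that
$\bar ff$ is at bounded distance from the identity. By symmetry so is $f\bar f$. Thus
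$f$ is a quasi-isometry.

To see that $f$ induces $\phi$, let $x_n$ converge to an end $\xi$. If $U$ is a
component of the complement of a ball and $\xi\in U$, then for large $n$ it contains
$B(x_n,r_0)$, and hence two ends of $\tau_{x_n}$. By continuity, any such neighbourhood
$U'$ of $\phi\xi$ eventually contains two ends of $\phi\tau_{x_n}$, and so meets
$B(f(x_n),R)$. Since $f(x_n)$ leaves every finite set, it eventually lies in $U'$.

Finally, if a quasi-isometry $g$ induces $\phi$, then $g(x)$ is an $R'$-centre of
$\phi\tau_x$ for some $R'$ independent of $x$. By Lemma \ref{centres}, $g$ is at
bounded distance from $f$. Together with Lemma \ref{forward}, this completes the
proof.
\end{proof}

\section{Assembling Quasi-Isometries}

In this section we prove Theorem \ref{Limit}. Groups are identified with their Cayley
graphs, $\sim$ denotes quasi-isometry, and ``close'' means at uniformly bounded
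distance.

We use the following standard facts (\cite{S}, \cite{DD}). Factors of a finitely
generated group $G$ are finitely generated, and a factor of a factor is a factor. If
$A\le G$ is finitely generated, any splitting of $G$ has an $A$-invariant subtree which
is a splitting of $A$. This subtree contains every vertex whose stabilizer in $A$ is
infinite. Up to isomorphism $G$ has only countably many splittings, as each is
described by finitely many elements of $G$. We also need two published theorems.

\begin{theorem}[{\cite[Theorem 0.3]{PW}}]\label{PWthm}
Two finitely generated groups with infinitely many ends are quasi-isometric if they
have splittings whose infinite vertex groups represent the same set of quasi-isometry
types.
\end{theorem}

In \cite{PW} finite vertex groups count as one more type. This makes no difference,
since a trivial vertex group can be added to any splitting.

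\begin{theorem}[{\cite[Theorem II.2.20]{DD}}, see also \cite{TW}]\label{DDthm}
For every $k\ge1$, a finitely generated group $G$ has a splitting, with edge
stabilizers of order at most $k$, with the following property. If $A\le G$ fixes a
vertex and $U\subset G$ has at most $k$ boundary edges, then $A\cap U$ or
$A\setminus U$ is finite.
\end{theorem}

The cited theorem gives a nested invariant family of sets with at most $k$ boundary
edges, falling into finitely many orbits, such that every $U$ as above is a Boolean
combination of its members. The splitting is the dual tree. The stated property holds
for members of the family because edge stabilizers are finite, and it passes to Boolean
combinations.

A quasi-isometry need not carry factors to factors, so we need a geometric
substitute. Call a finitely generated group $A$ a {\bf coarse factor} of $H$ if there
are coarsely Lipschitz maps $i:A\to H$ and $\pi:H\to A$ such that $\pi i$ is close to
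the identity, and such that $x$ is close to $i(A)$ whenever $x,x'$ are adjacent and
$\pi(x)\ne\pi(x')$. The last condition then also holds for $x,x'$ at any fixed
distance.

A factor $A=H_v$ is a coarse factor, with $i$ the inclusion. To see this, choose
$a_e\in A$ for each edge $e$ at $v$ so that the edges $a_e^{-1}e$ form a finite set.
Put $\pi(h)=h$ for $h\in A$, and $\pi(h)=a_e$ if $[v,hv]$ begins with $e$. Suppose that
$\pi(h)\ne\pi(hs)$ for a generator $s$. Then either $h\in A$, or $e$ lies on $h[v,sv]$.
In the second case $h^{-1}e$ lies in a fixed finite set, and hence so does $h^{-1}a_e$.
So $h$, and likewise $hs$, is close to its image under $\pi$, as required.

Our aim is to show that a group with infinitely many ends absorbs its coarse factors.
This needs free products of spaces which are not homogeneous. Let $F_1,\dots,F_l$ be
infinite graphs with base points. A {\bf tree of spaces} of type $(F_1,\dots,F_l)$ is
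built by starting from a copy of $F_1$, attaching copies of the $F_j$ to its vertices,
doing the same to the new copies, and so on. Each new copy is attached by one edge
ending at its base point, and the number attached at a vertex is uniformly bounded. The
tree of spaces is {\bf full} if, for some $R$, in every copy and for every $j$ the
vertices at which a copy of $F_j$ is attached are $R$-dense. The following proof adapts
the sliding of edges along a ray used in \cite{PW}.

\begin{lemma}\label{full}
Any two full trees of spaces of the same type are quasi-isometric.
\end{lemma}

\begin{proof}
Let $R$ work for both. In each $F_j$ fix a maximal $(2R+1)$-separated set, which we call
the net. Fix also a sequence $p_1,p_2,\dots$ of distinct net points with
$\dist(p_k,p_{k+1})$ bounded. We show that each of the two spaces is quasi-isometric to
the tree of spaces in which exactly one copy of each $F_j$ is attached at each net point,
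and nothing is attached elsewhere.

First move every attaching edge to a nearest net point of the same copy. Each net point
now carries, for each $j$, a nonempty bundle of boundedly many copies of $F_j$. Choose a
leader in each bundle. Then make the following change simultaneously for all bundles. If
the bundle consists of copies $c_0,\dots,c_n$ of $F_j$, with leader $c_0$, detach
$c_1,\dots,c_n$ and attach them at the points $p_1,\dots,p_n$ of $c_0$. To make room, for
every $k$ move the leader of the $F_j$-bundle at $p_k\in c_0$ to $p_{k+n}\in c_0$.

The result is the required tree of spaces. A leader has moved a bounded distance within
the copy to which it was attached. Any other copy has moved to a point near the base
point of its leader. So the endpoints of an attaching edge of either graph are close in
the other, and the identity on vertices is bilipschitz.
\end{proof}

\begin{lemma}\label{absorb}
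If $H$ has infinitely many ends and $A$ is an infinite coarse factor of $H$, then
$A*H\sim H$.
\end{lemma}

\begin{proof}
Let $Y$ be a neighbourhood of $i(A)$ so large that $\pi$ takes a constant value $\pi(Z)$
on each component $Z$ of $H\setminus Y$. Every $y\in Y$ is close to $i\pi(y)$, so the
boundary of $Z$ is close to $i(\pi(Z))$. Hence there are finitely many components up to
translation, and boundedly many with any given value of $\pi$. The finite components have
bounded size, and we add them to $Y$. Give each remaining component a base point adjacent
to $Y$, and let $Z_1,\dots,Z_l$ represent the resulting based graphs up to translation.

Form a graph $H'$ by attaching each remaining component $Z$ to the vertex $\pi(Z)$ of $A$.
Define $q:H\to H'$ to be $\pi$ on $Y$ and the identity on each $Z$. Define
$\bar q:H'\to H$ to be $i$ on $A$ and the identity on each $Z$. Both maps send adjacent
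vertices to close vertices, and they are coarse inverses. So $q$ is a quasi-isometry.
Choose the base point of $H$ in $Y$, and use its image under $q$ as the base point of $A$.

Each of $H*H$ and $H*H*A$ is quasi-isometric to a tree of spaces of type $(H,A)$, in which
a copy of $H$ is attached at every vertex other than the base points. Replace every copy
of $H$ by $H'$, moving the attaching edges by $q$. We obtain a quasi-isometric tree of
spaces of type $(A,Z_1,\dots,Z_l)$. In each copy of $A$ or $Z_j$, the vertices at which a
copy of $H'$ is attached are uniformly dense.

Now fix one copy of each $Z_j$ in $H'$. In every copy of $H'$ other than the initial one,
detach these $l$ graphs and attach them to the vertex at which that copy of $H'$ is
attached. This moves edges a bounded distance, and makes the tree of spaces full. By Lemma
\ref{full}, $H*H\sim H*H*A$. By Theorem \ref{PWthm}, $H\sim H*H$ and $H*H*A\sim A*H$.
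\end{proof}

For the converse we need a version of the lemma of \cite[Section 3]{PW} which places a
one-ended group near a single vertex space.

\begin{lemma}\label{near}
Let $f:G\to H$ be a quasi-isometry, $(A_n)$ a limit factor of $G$, and $T$ a splitting of
$H$. Then some $f(A_n)$ lies in a bounded neighbourhood of a vertex stabilizer $H_v$.
\end{lemma}

\begin{proof}
Fix a vertex $v_0$ of $T$, and put $\nu(g)=f(g)v_0$. Each edge of $T$ determines two
half-trees. Their preimages under $h\mapsto hv_0$ have finite boundary and fall into
finitely many $H$-orbits. So their preimages under $\nu$ have boundaries of uniformly
bounded diameter, with at most $k$ edges, say. Choose $n$ so that $A=A_n$ fixes a vertex of
the splitting in Theorem \ref{DDthm}.

For each edge of $T$, all but finitely many elements of $A$ map to one side. Orient the edge
towards that side. The number of exceptional elements has a uniform bound $M$. Indeed, if
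$A$ meets both a preimage $U$ and its complement, then the boundary of $U$ is close to $A$,
and there are only finitely many such $U$ up to translation by $A$.

No vertex has two outgoing edges. There is no infinite oriented ray, since any $M+1$
elements of $A$ would be exceptional for an edge far enough along it. So there is a vertex
$v$ all of whose edges point towards it, and at most $M$ elements of $A$ map to each branch
at $v$. It follows that within $M$ steps of any $a\in A$, in the Cayley graph of $A$, there
are adjacent $a',a''$ with $v\in[\nu(a'),\nu(a'')]$. Then $f(a')^{-1}v$ lies in a fixed
finite set of vertices. Thus $f(a')$ lies in a fixed finite union of right cosets of $H_v$,
and $f(a)$ is close to $H_v$.
\end{proof}

We now prove Theorem \ref{Limit}.

\begin{proof}
Let $f:G\to H$ be a quasi-isometry with coarse inverse $\bar f$, and let $(A_n)$ be a limit
factor of $G$. We use the fact that the intersection of bounded neighbourhoods of two
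subgroups lies in a bounded neighbourhood of their intersection. List the splittings
$T_1,T_2,\dots$ of $H$, let $v_j\in T_j$ be given by Lemma \ref{near}, and put
$B_m=H_{v_1}\cap\dots\cap H_{v_m}$. For each $m$, the set $f(A_n)$ is close to $B_m$ for all
large $n$. So $B_m$ is infinite. It is the stabilizer of $v_m$ in $B_{m-1}$, and so by
induction it is a factor. Thus $(B_m)$ is a limit factor of $H$.

Fix $n$, and write $A_n=G_v$ for a vertex $v$ of some splitting. By Lemma \ref{near}, some
$\bar f(B_m)$ is close to $G_w$ for a vertex $w$ of this splitting. Then $A_{n'}$ is close to
both $G_v$ and $G_w$ for large $n'$. So $G_v\cap G_w$ is infinite, and $v=w$. Thus
$\bar f(B_m)$ is close to $A_n$. Using $\bar f$ and $f$ alternately, each followed by a
nearest point map, we see that $(A_n)$ and $(B_m)$ are quasi-isometric.

Conversely, suppose that every limit factor of $G$ is quasi-isometric to one of $H$. We first
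show that each has a term which is a coarse factor of $H$. Take three consecutive maps
\[
B'\xleftarrow{\ u\ }A'\xleftarrow{\ v\ }B\xleftarrow{\ w\ }A
\]
as in the definition, where $A\le A'$ are factors of $G$ and $B\le B'$ are factors of $H$. Let
$\pi_A:G\to A$ and $\pi_B:H\to B$ be the retractions constructed above. Put $i=w$ and
$\pi=\pi_Av\pi_B$. Then $\pi i$ is close to the identity. Suppose that $x,x'$ are adjacent and
$\pi(x)\ne\pi(x')$. Then $x$ is close to $b=\pi_B(x)$, and $v(b)$ is close to some $a\in A$,
hence to $vw(a)$. Applying $u$, we find that $b$ is close to $w(a)$. So $A$ is a coarse factor
of $H$.

Call a factor $A$ of $G$ {\bf absorbed} if $A*H\sim H$. By Lemma \ref{absorb}, every limit
factor of $G$ has an absorbed term. By Theorem \ref{PWthm}, finite factors are absorbed. If a
splitting of $A$ has absorbed vertex groups $V_1,\dots,V_k$, then repeated use of the same
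theorem gives
\[
A*H\sim V_1*\dots*V_k*H\sim V_1*\dots*V_{k-1}*H\sim\dots\sim H,
\]
so $A$ is absorbed.

Suppose that $A_0=G$ is not absorbed, and list the splittings $T_1,T_2,\dots$ of $G$. If
$A_{n-1}$ is not absorbed, the splitting it inherits from $T_n$ has a vertex group $A_n$ which
is not absorbed. This produces a limit factor with no absorbed term, a contradiction. Hence
$G*H\sim H$. If the hypothesis also holds with $G$ and $H$ exchanged, then $G\sim G*H\sim H$.
\end{proof}

To recover the accessible case, note that some term of a limit factor then lies in a one-ended
vertex group $V$. Since $V$ fixes a vertex in every splitting, it contains no infinite factor
but itself. So the sequence stabilizes at $V$, and conversely the constant sequence $V$ is a
limit factor. For such sequences, quasi-isometry has its usual meaning.

\section{Separating Quasi-Isometry Classes}

In this section we prove Theorem \ref{Examples}. As in Dunwoody's construction \cite{D}, we
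amalgamate an infinite line of finite groups with a one-ended group, over a locally finite
subgroup. Our finite groups are modelled on those of Wilkes \cite{W}. Only the embedding of the
locally finite subgroup will vary.

Let $E$ be the elementary abelian $2$-group with basis $g_1,g_2,\dots$, $e_1,e_2,\dots$. Put
$E_0=1$, and for $n\ge1$ put
\[
E_n=\langle g_1,\dots,g_{n^2},e_1,\dots,e_n\rangle,\qquad h_n=g_{n^2}.
\]
Let $D_n$ be the dihedral group of order $8$ generated by involutions $z_{n-1}$ and $h_n$, and
let $z_n=(z_{n-1}h_n)^2$ be its central involution. Put
\[
P_n=D_n\times E_{n-1},\qquad K_n=\langle z_n\rangle\times\langle h_n\rangle\times E_{n-1}.
\]
The group $K_n$ is a subgroup of $P_n$, and also of $\langle z_n\rangle\times E_n\le P_{n+1}$.
Let
\[
P=P_1*_{K_1}P_2*_{K_2}P_3*_{K_3}\cdots .
\]
Then $E\le P$. The subgroup $P_{>m}$ generated by the $P_n$ with $n>m$ equals
$\langle z_m,E\rangle$. An element of $\bigcap_mP_{>m}$ lies in $K_m$ for all large $m$, and
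$K_m\cap K_{m+1}\le E$. So $\bigcap_mP_{>m}=E$.

Let $F$ be the free group on $a,b$, let $\Lambda=F\times\langle t\rangle\cong F\times\Z$, and let
$Q=\Z/2\Z\wr\Lambda$. Write elements of $Q$ as pairs $(f,\lambda)$, where
$f:\Lambda\to\Z/2\Z$ has finite support. Let $\delta_\sigma\in Q$ be the lamp at
$\sigma\in\Lambda$, so that right multiplication by $\delta_\sigma$ changes the value of $f$ at
$\lambda\sigma$. With generators $a,b,t,\delta_1$, the word length of $\delta_\sigma$ is
$2|\sigma|+1$. The group $Q$ is one-ended, since its infinite locally finite normal subgroup
fixes a unique vertex in any splitting. Put $M_n=100\,(n+1)!$ and
\[
u_n=a^{M_n+1}b\,a^{M_n+2}b\cdots a^{M_n+100}b,
\qquad\text{so that}\qquad 100M_n<|u_n|\le200M_n .
\]

Given $x\in\PP$, put $\sigma_n=u_nt^{x_n|u_n|}$ and $L_n=|\sigma_n|=(1+x_n)|u_n|$. Embed $E$ in
$Q$ by $g_j\mapsto\delta_{t^j}$ and $e_n\mapsto\delta_{\sigma_n}$, and define
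\[
G_x=P*_EQ .
\]
This group is generated by $a,b,t,\delta_1,z_0$, and its Cayley graph has valence $8$. Killing
$z_0$ retracts it onto $Q$, so $Q$ is isometrically embedded. For each $m$ there is a splitting
\begin{equation}\label{split}
G_x=P_1*_{K_1}\cdots*_{K_{m-1}}P_m*_{K_m}R_m,\qquad R_m=P_{>m}*_EQ=\langle z_m,Q\rangle .
\end{equation}
In particular $G_x$ has infinitely many ends.

\begin{lemma}\label{oneended}
The group $R_m$ fixes a vertex in every splitting of $G_x$ whose edge stabilizers have order less
than $|E_m|$. Every one-ended subgroup of $G_x$ is conjugate into $Q$, and $G_x$ has no one-ended
factor.
\end{lemma}

\begin{proof}
The one-ended group $Q$ fixes a vertex, and so does the finite group
$\langle z_m\rangle\times E_m$. These vertices coincide because $E_m$ fixes no edge. This proves
the first claim.

Let $V$ be a one-ended subgroup. By (\ref{split}), it is conjugate into $R_m$ for every $m$. Suppose
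that $g\in V$ is not conjugate into $P$ or $Q$. Then it is conjugate to a cyclically reduced word
$p_1q_1\cdots p_lq_l$ in $P*_EQ$. For each $m$, it is also conjugate to a cyclically reduced word in
$P_{>m}*_EQ$. By the conjugacy theorem for amalgams \cite[Theorem IV.2.8]{LS}, the two words differ
by a cyclic permutation and conjugation by an element of $E$. So $p_1\in EP_{>m}E=P_{>m}$ for all
$m$, and $p_1\in E$, a contradiction. Thus every element of $V$ is elliptic in the tree of $P*_EQ$.
Being finitely generated, $V$ is conjugate into $P$ or $Q$. The first case is impossible, as $P$ is
locally virtually free.

Finally, suppose that $V\le Q$ is an infinite stabilizer of a vertex $v$ in some splitting. For large
$m$ the group $R_m$ fixes a vertex, which is fixed by $V$ and so equals $v$. Then $z_m\in V\le Q$,
which is false.
\end{proof}

To construct quasi-isometries between these groups we shear $\Lambda$ in the direction of $t$. The
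next lemma is a small cancellation argument, close in spirit to the construction of weakly bounded
cohomology classes by Frigerio and Sisto \cite{FS}.

\begin{lemma}\label{shear}
Let $K$ and $c_n$ be integers with $|c_n|\le K|u_n|$. There is a $2K$-Lipschitz function
$\psi:F\to\Z$ with $\psi(1)=0$ and $\psi(gu_n)-\psi(g)=c_n$ for all $g$ and $n$.
\end{lemma}

\begin{proof}
By a segment we mean a path $[g,gu_n]$ in the Cayley tree of $F$. The words $u_n$ are positive, and
a subword $ba^jb$ determines both $n$ and its position in $u_n$. So the overlap of $[g,gu_n]$ with any
other segment contains at most one letter $b$, and has length at most $2M_n+201<|u_n|/10$.

The top of a segment $I$ is its vertex nearest to $1$. Call an edge of $I$ private to $I$ if its
farther endpoint is at distance at least $|I|/10$ from the top. At most $|I|/5$ edges of $I$ are not
private to it. If an edge private to $I$ lies on another segment $I'$, then the top of $I'$ is
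strictly farther from $1$ than that of $I$, since otherwise the overlap would be too long. In
particular no edge is private to two segments.

We define the increments of $\psi$ along edges. Edges private to no segment get increment $0$. Treat
the segments by induction on the distance from $1$ to their tops. On reaching $I=[g,gu_n]$, the
increments on its non-private edges have been fixed, and contribute at most $2K|I|/5$ in absolute
value. Its private edges, of which there are at least $4|I|/5$, are still free. Since
$K|I|+2K|I|/5\le8K|I|/5$, we can give them integer increments in $[-2K,2K]$ so that the total along
$I$ is $c_n$.
\end{proof}

\begin{lemma}\label{same}
If $\sup_n|x_n-y_n|<\infty$, then $G_x$ and $G_y$ are quasi-isometric.
\end{lemma}

\begin{proof}
Apply Lemma \ref{shear} with $c_n=(y_n-x_n)|u_n|$, and put $\theta(gt^j)=gt^{j+\psi(g)}$ for
$g\in F$. This is a bilipschitz bijection of $\Lambda$ which fixes $1$ and satisfies
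\[
\theta(\lambda t)=\theta(\lambda)t,\qquad
\theta(\lambda\sigma_n(x))=\theta(\lambda)\sigma_n(y).
\]
Hence $\Theta(f,\lambda)=(f\circ\theta^{-1},\theta(\lambda))$ is a bilipschitz bijection of $Q$ which
fixes $1$ and satisfies $\Theta(qe)=\Theta(q)e$ for $e\in E$. Here $E$ is embedded using $x$ on the
left and using $y$ on the right.

Choose representatives for the nontrivial left cosets of $E$ in $P$, and in $Q$ for the embedding given
by $x$. The map $\Theta$ carries the latter to representatives for the embedding given by $y$. Every
element of $G_x$ is uniquely an alternating product of representatives followed by an element of $E$.
Applying $\Theta$ to the representatives from $Q$ therefore defines a bijection $\Phi:G_x\to G_y$.

Let $w$ be an alternating product of representatives. If it does not end in $P$, then
$\Phi(wp)=\Phi(w)p$ for $p\in P$. If it does not end in $Q$, then $\Phi(wq)=\Phi(w)\Theta(q)$ for
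$q\in Q$. So $\Phi$ preserves the edges labelled $z_0$, and stretches the other edges by a bounded
amount. The same holds for $\Phi^{-1}$.
\end{proof}

To tell the groups apart, we compare the size of a cut with its diameter. This is a quantitative form
of the comparison between accessibility and diameter-accessibility in \cite{C}. For a graph $X$, let
$\sep_X(k)$ be the least $r\ge1$ such that any two ends which can be separated by at most $k$ vertices
can be separated by a ball of radius $r$. If a set separates two ends, then a bounded neighbourhood of
its image under a quasi-isometry separates their images. So for quasi-isometric $X,X'$ there is an
integer $C$ with
\begin{equation}\label{sep}
\sep_{X'}(k)\le C\sep_X(Ck)\quad\text{for all }k .
\end{equation}

\begin{lemma}\label{size}
There is a constant $C_1$ such that, for all $x$ and all large $n$,
\[
L_n/4\le\sep_{G_x}(k)\le C_1L_n\qquad\text{whenever}\qquad 4|E_n|\le k<|E_{n+1}|/8 .
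\]
\end{lemma}

\begin{proof}
Put $m=n+1$. From $|z_j|\le2|z_{j-1}|+2(2j^2+1)$ we get $|z_j|=O(2^j)$. Also
$\sum_{j<n}L_j\le200\sum_{j<n}(j+1)M_j\le200M_n\le2L_n$. Hence all elements of $K_1,\dots,K_m$ have
length at most $C_1L_n$, for a suitable integer $C_1$.

Let $T$ be the tree of (\ref{split}), and let $\Delta\subset T$ be the fundamental segment. Its edges
$\epsilon_j$ have stabilizers $K_j$, and its last vertex $v$ has stabilizer $R_m$. Map $G_x$ to $T$ by
$g\mapsto gv$. Edges labelled by generators of $Q$ are collapsed. Since $z_0\in P_1$, the geodesic
$[gv,gz_0v]$ lies in $g\Delta\cup gz_0\Delta$. It follows that a path whose endpoints map to opposite
sides of $g\epsilon_j$ meets $gK_j$. Call this coset the {\bf wall} of $g\epsilon_j$. It lies in a ball
of radius $C_1L_n$.

For the lower bound, let $\omega$ be the end containing the rays of $Q$. As $z_n\in P_m\setminus K_m$,
the wall $K_m$ separates $\omega$ from $z_n\omega$. It has $4|E_n|$ vertices. Let $\gamma$ be a geodesic
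from $1$ to $z_n$. Since $e_n$ commutes with $z_n$, both $\gamma$ and $e_n\gamma$ join $Q$ to $z_nQ$.
They are at distance at least $2L_n-2|z_n|$ from each other.

Consider a ball $B(p,r)$ with $3r<L_n-|z_n|$. One of our two paths stays at distance more than $3r$ from
$p$. Through each of its endpoints $g$ runs the geodesic line $g\langle t\rangle$, and at least one half
of this line misses the ball. These half-lines lie in $Q$ and $z_nQ$ respectively, so the ball does not
separate $\omega$ from $z_n\omega$. Thus $\sep_{G_x}(k)\ge(L_n-|z_n|)/3\ge L_n/4$ for large $n$.

For the upper bound, let $\xi,\xi'$ be distinct ends which no wall separates. We show that no $k$
vertices separate them. Orient each edge of $T$ towards the half-tree whose preimage contains $\xi$ and
$\xi'$. No vertex has two outgoing edges. Suppose there is an infinite oriented ray. For an edge on it,
the preimage of the forward half-tree, together with a ball of radius $C_1L_n$ containing the wall, is a
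connected set containing $\xi$ and $\xi'$. Far along the ray this set misses any given finite set, which
contradicts $\xi\ne\xi'$.

So there is a vertex $w$ all of whose edges point towards it. A ray representing $\xi$ cannot remain in
the preimage of a single branch at $w$. Infinitely often, therefore, it visits the preimage of $w$ or the
wall of an edge at $w$. This forces $w=gv$ for some $g$, since for other vertices these sets have finite
union. The coset $gR_m$ contains all these sets, so the ray meets it infinitely often. The same is true
for $\xi'$.

If at most $k$ vertices separated $\xi$ from $\xi'$, we would obtain a set $U$ with at most $8k$ boundary
edges such that $R_m\cap U$ and $R_m\setminus U$ are both infinite. As $8k<|E_m|$, this contradicts
Theorem \ref{DDthm} and Lemma \ref{oneended}.
\end{proof}

It remains to prove Theorem \ref{Examples}.

\begin{proof}
Suppose that $G_x\sim G_y$, and let $C$ be as in (\ref{sep}). Since $|E_{n+1}|/|E_n|\to\infty$, both
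$4|E_n|$ and $4C|E_n|$ lie in the range of Lemma \ref{size} for large $n$. So
$L_n(y)\le4CC_1L_n(x)$ for large $n$, that is,
\begin{equation}\label{mult}
\sup_n\frac{1+y_n}{1+x_n}<\infty .
\end{equation}

A change of parameters closes the gap between (\ref{mult}) and Lemma \ref{same}. List the pairs $(i,j)$
with $i\ge1$ and $0\le j\le i$ lexicographically. For $p\in\PP$ put $x_n(p)=|p_i-j|$, where $(i,j)$ is the
$n$th pair. As $i\le n$, we have $x(p)\in\PP$. Define $J_p=G_{x(p)}$. Part (1) is Lemma \ref{oneended}.

If $p-p'$ is bounded then so is $x(p)-x(p')$, and $J_p\sim J_{p'}$ by Lemma \ref{same}. Conversely, suppose
that $J_p\sim J_{p'}$. At the pair $(i,p_i)$ we have $x_n(p)=0$ and $x_n(p')=|p_i-p'_i|$. So $p-p'$ is
bounded by (\ref{mult}). This proves (2).

Finally, $J_p$ has a presentation on our five generators in which each relator depends on only finitely many
coordinates of $p$. The set of $p$ for which a given word is trivial is therefore open, and the family is
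Borel.
\end{proof}

The quasi-isometries of Lemma \ref{same} depend on having a one-ended subgroup to shear. Theorems
\ref{Ends} and \ref{Limit} apply equally to groups with no one-ended subgroups at all, but we do not know
whether quasi-isometry remains a complete $K_\sigma$ equivalence relation on that class.

\end{document}
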